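# Uniqueness and stability of energy-maximizing vortex dipoles, from point vortices to the Sadovskii patch

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider planar vortex dipoles that maximize kinetic energy under bounds on mass, impulse and an $L^p$ norm. For every $1<p\le\infty$ and all values of the bounds, we prove that the maximizer is unique up to translation and orbitally stable. This includes the variational Sadovskii patch. We also settle the intermediate regime left open by Abe, Jeong, Qin and Zhan. Finally, we obtain the curve of patch pairs joining point vortices to a touching pair that was conjectured by Deem–Zabusky and Pierrehumbert.

## 1. Introduction

A vorticity that is odd in $y$ is determined by its restriction $\omega$ to $H=\{z=(x,y):y>0\}$. Set
$$G(z,z')=\frac1{4\pi}\log\Big(1+\frac{4yy'}{|z-z'|^2}\Big),\qquad G\omega=\int_H G(\cdot,z')\,\omega(z')\,dz',$$
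$$\kappa(\omega)=\int_H\omega,\qquad P(\omega)=\int_H y\,\omega,\qquad E(\omega)=\frac12\int_H\omega\, G\omega .$$
For $1<p\le\infty$ and $0<m\le\infty$, consider the problem
$$\text{maximize }E(\omega)\quad\text{subject to}\quad \omega\ge0,\quad \kappa(\omega)\le m,\quad P(\omega)\le1,\quad \|\omega\|_p\le1. \tag{1.1}$$
Other bounds on $P$ and $\|\omega\|_p$ reduce to these by the scalings $\omega\mapsto t\,\omega(\cdot/\lambda)$. Maximizers are traveling waves of the Euler equation. Compactness arguments give stability of the *set* of maximizers in such problems [BNL, AC, ACJSW]. Uniqueness is what turns this into stability of an individual wave.

### Best previous results

- **Lamb dipole.** For $p=2$ and inactive mass constraint, the maximizer is the explicit Lamb dipole (Burton [B], Abe–Choi [AC]).
- **Concentrated pairs.** Cao, Qin, Zhan and Zou [CQZZ] proved uniqueness and stability of well-separated pairs.
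- **The two ends of the $p=2$ family.** For problem (1.2) below, Abe, Jeong, Qin and Zhan [AJQZ] proved uniqueness near the Lamb dipole and for large impulse. They state the intermediate regime as open.
- **Sadovskii vortices.** For $m=\infty$, maximizers touch the axis [CJS, ACJSW]. Their geometry was determined by Qin–Sim–Woo [QSW] and Huang–Tong [HT2]. Del Pino, Musso and Wei [DMW] proved nondegeneracy of a particular Sadovskii patch. Uniqueness for $p\ne2$ is posed as open in [QSW, §1.5].
- **The curve of patches.** Following their computations, Deem–Zabusky [DZ] and Pierrehumbert [Pi] conjectured a curve of simply connected patch pairs that starts at point vortices and ends with patches touching at a right angle; see [HM]. Hmidi and Mateu [HM] constructed its beginning. García and Haziot [GH] continued it globally, without identifying the limit as a Sadovskii patch.

### New results

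Translations always act in $x$.

**Theorem 1 (uniqueness).** For all $p\in(1,\infty]$ and $m\in(0,\infty]$, problem (1.1) has exactly one maximizer up to translation. The centered maximizer depends continuously on $m$ in $L^1$. There is $m_*(p)\in(0,\infty)$ such that:

- for $m<m_*$, the maximizer has mass $m$ and its support is disjoint from the axis;
- for $m\ge m_*$, it is one and the same Sadovskii vortex, of mass $m_*$.

**Theorem 2 (the problem of [AJQZ]).** For all $\lambda,\iota,m>0$, the problem
$$\text{maximize }E(\omega)-\frac1{2\lambda}\|\omega\|_2^2\quad\text{subject to}\quad\omega\ge0,\quad\kappa(\omega)\le m,\quad P(\omega)=\iota \tag{1.2}$$
has exactly one maximizer up to translation. It is a rescaled maximizer of (1.1) with $p=2$.

**Theorem 3 (stability).** Let $\bar\omega$ maximize (1.1). Put $r=p$ if $p<\infty$ and $r=2$ if $p=\infty$, and let $\|\omega\|_Y=\|(1+y)\omega\|_1+\|\omega\|_r$. For each $\varepsilon>0$ there is $\delta>0$ with the following property. If $\omega(0)\ge0$ is bounded, has bounded support, and $\|\omega(0)-\bar\omega\|_Y<\delta$, then the Yudovich solution satisfies
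$$\inf_{\tau\in\mathbb R}\|\omega(t)-\bar\omega(\cdot-(\tau,0))\|_Y<\varepsilon\qquad\text{for all }t.$$

**Theorem 4 (the curve of patches).** Let $p=\infty$ and $0<m<m_*$. The maximizer is the indicator of a domain $\Omega_m$ bounded by one $C^1$ Jordan curve. As $m\to0$,
$$\operatorname{diam}\Omega_m/\operatorname{dist}(\Omega_m,\partial H)\to0.$$
As $m\to m_*$, the centered patches converge in $L^1$ to the variational Sadovskii patch.

The limiting patch meets the axis at right angles [QSW, HT2], so this is the conjectured curve. We do not classify arbitrary traveling waves. In particular, we do not decide whether the fixed-point patch of [HT1] is a maximizer.

### Method

We start from the idea used for thin vortex rings by Cao, Qin, Yu, Zhan and Zou [CQYZZ]. The normalized difference of two solutions tends to an element of the linearized kernel. A Pohozaev identity eliminates this element, and uniqueness then yields stability. In [CQYZZ] the kernel is known because the core is close to a Rankine vortex.

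Here there is no explicit profile, and we use a Morse index bound instead. It forces a quotient of normal derivatives to be monotone along the axis. That monotonicity is incompatible with the translation and dilation Pohozaev identities (Section 4). We then continue in the exponent and the flux constant to the Lamb dipole. The scheme of nodal counting followed by continuation is due to Lin [Li] and Frank–Lenzmann [FL] in other settings.

## 2. Preliminaries

Let $D$ be the completion of $C_c^\infty(H)$ in the norm $\|h\|_D=\|\nabla h\|_2$. Hardy's inequality reads $\|h/y\|_2\le2\|h\|_D$, and $2E(\omega)=\|\omega\|_{D^*}^2$. Let $\Pi(x,z')=y'/(\pi|(x,0)-z'|^2)$ be the Poisson kernel. We have
$$G(z,z')\le\min\Big\{\frac{y}{\pi|z-z'|},\ \frac{yy'}{\pi|z-z'|^2},\ \frac1{2\pi}\log\frac{y+y'}{|y-y'|}\Big\}.\tag{2.1}$$

Call $\omega\ge0$ *Steiner* if it is even in $x$ and nonincreasing in $|x|$. If such an $\omega$ is nonzero and has finite impulse, $G\omega$ is strictly decreasing in $|x|$.

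Put $\gamma=1/(p-1)\in[0,\infty)$, $q=\gamma+1$ and $\vartheta=2/(q+2)$. Let $f(t)=t^\gamma$ for $t>0$ and $f(t)=0$ for $t\le0$. Let $F(t)=t_+^q/q$.

**Lemma 2.1.** (a) For $h\in D$, $\theta>0$ and $1\le r<\infty$,
$$|\{|h|>\theta y\}|\le4\theta^{-2}\|h\|_D^2,\qquad\int(|h|-\theta y)_+^r\le C_r\theta^{-2}\|h\|_D^{r+2}.\tag{2.2}$$
Consequently,
$$\|\omega\|_{D^*}\le C\,P(|\omega|)^{\vartheta}\|\omega\|_p^{1-\vartheta}.\tag{2.3}$$

(b) $G\omega(z)/y\to0$ as $|z|\to\infty$, uniformly over Steiner $\omega$ with $P(\omega)\le M$ and $\sup_z\|\omega\|_{L^4(B_1(z))}\le M$.

*Proof.* (a) (Compare [HT2, Lemma 2.1].) Hardy's inequality gives the first bound. Thus $w=(|h|-\theta y)_+$ satisfies $\|\nabla w\|_2\le3\|h\|_D$. The Sobolev inequality $\int w^r\le C_r|\{w>0\}|\,\|\nabla w\|_2^r$ gives the second bound. For $\|h\|_D=1$ we get $\int|\omega h|\le\theta P(|\omega|)+C\theta^{-2/q}\|\omega\|_p$. Optimize in $\theta$.

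(b) By (2.1), $G\omega(z)/y\le C_R\|\omega\|_{L^3(B_R(z))}+M/(\pi R^2)$. By interpolation it suffices to show that the mass in $B_R(z)$ tends to zero. For large $y$ this mass is at most $M/(y-R)$. For large $|x|$, splitting at height $\eta$ and using monotonicity bounds it by $C_RM\eta^{3/4}+RM/(\eta(|x|-R))$. ∎

### Solutions

A *solution* with parameters $\beta=(\gamma,k)\in[0,\infty)^2$ is a function $\psi=G\omega$, where $\omega\ne0$ is Steiner and bounded, has bounded support, and satisfies
$$\omega=f(\Psi),\qquad\Psi:=\psi-y-k.$$
It is a wave of speed one with *core* $\{\Psi>0\}$. Its gradient is log-Lipschitz on $\bar H$ and is $O(|z|^{-2})$ at infinity. If $\gamma>0$, then $\psi\in C^2(\bar H)$. Convergence "in $C^1$" means uniform convergence of $\psi$ and $\nabla\psi$ on $\bar H$.

Let $u(x)=\psi_y(x,0)$ and $z^*=(-x,y)$. Let $\nu$ be the finite positive measure $-\partial_x\omega$ on $\{x>0\}$. Then
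$$-\psi_x(z)=\int[G(z,z')-G(z,z'^*)]\,d\nu,\qquad b(x):=-u'(x)=\int[\Pi(x,z')-\Pi(x,z'^*)]\,d\nu.\tag{2.4}$$
Both integrands are positive for $x>0$. The function $b$ is integrable and locally bounded below on $(0,\infty)$, and $b(x)\ge cx^{-3}$ for large $x$.

Multiplying $-\Delta\psi=\omega$ by $z\cdot\nabla\psi$ and by $\psi_y$ gives $\int\omega\,z\cdot\nabla\psi=0$ and $\int\omega\psi_y=\frac12\int u^2dx$. Since $\omega\nabla\Psi=\nabla F(\Psi)$, we obtain the Pohozaev identities
$$P=2\int F(\Psi),\qquad 2E=(\gamma+3)\int F(\Psi)+k\kappa,\qquad\frac12\int u^2dx=\kappa=\int u\,dx.\tag{2.5}$$
The last identity gives the central speed estimate (compare [CJS])
$$u(0)>2.\tag{2.6}$$
Define $x_s>0$ by $u(x_s)=1$.

### The Morse index

For a $C^1$ function $\Phi$, let $f'(\Phi)$ denote the measure $\gamma\Phi^{\gamma-1}1_{\{\Phi>0\}}dz$ if $\gamma>0$. If $\gamma=0$, it denotes arclength on $\{\Phi=0\}$ divided by $|\nabla\Phi|$. Using $\Phi$ as a local coordinate gives the following fact.

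**(R)** Locally in $\{\nabla\Phi\ne0\}$, the measure $f'(\Phi)$ depends weakly continuously on $(\gamma,\Phi)\in[0,\infty)\times C^1$. It gives mass $O(\rho)$ to balls of radius $\rho$, uniformly for nearby $(\gamma,\Phi)$. For $\Phi_0,\Phi_1$ close to $\Phi$,
$$f(\Phi_1)-f(\Phi_0)=(\Phi_1-\Phi_0)\int_0^1f'\big((1-t)\Phi_0+t\Phi_1\big)\,dt.\tag{2.7}$$

For a solution, let $\mu$ be $f'(\Psi)$ restricted to $H\cap\{x\neq0\}$, where $\Psi_x\ne0$. Set
$$Q(h)=\|h\|_D^2-\int h^2d\mu\in[-\infty,\infty).$$
Let $\mathcal S(\beta)$ be the set of solutions for which $Q$ is not negative definite on any two-dimensional space of even functions in $C_c^\infty(H)$. Parity refers to $x$ unless stated otherwise.

Suppose such a space $V$ does exist. By monotone convergence and compactness of its unit circle, there is an even $\chi\in C_c^\infty(H\cap\{x\ne0\})$ with $0\le\chi\le1$ and
$$\|h\|_D^2<\int\chi h^2d\mu\qquad(0\ne h\in V).\tag{2.8}$$

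**Lemma 2.2.** Let $\beta_n\to\beta$ and $\psi_n\in\mathcal S(\beta_n)$, with bounded energies. Then the cores are uniformly bounded, and a subsequence converges in $C^1$ to an element of $\mathcal S(\beta)$.

*Proof.* By (2.2), $\omega_n$ is bounded in $L^4$. Also $P\le2E$, since $\psi_n>y$ on the core. Lemma 2.1(b) confines the cores to a fixed ball. Along a subsequence, $\omega_n\rightharpoonup\omega$ and $\psi_n\to\psi=G\omega$ in $C^1$.

Since $\sup|\nabla\psi_n|\ge1$, the limit is nonzero. It is Steiner, so $\{\Psi=0\}$ is a null set and $\omega=f(\Psi)$. If (2.8) held for $\psi$, then by (R) it would hold for $\psi_n$ with $n$ large. ∎

## 3. The zero set of $\Psi$

The first lemma is in the spirit of Monneau–Weiss [MW].

**Lemma 3.1.** If $\psi\in\mathcal S(0,k)$, then $\nabla\Psi\ne0$ on $\{\Psi=0\}\cap H$.

*Proof.* Write the core as $\{|x|<l(y)\}$. A singular zero must have the form $z_0=(0,y_0)$. It lies on the boundary of the core, since otherwise $\Psi$ would be harmonic and nonconstant near an interior maximum. We claim that $\mu(B_\rho(z_0))=\infty$ for every $\rho>0$.

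Suppose first that $y_0$ is an endpoint of a component of $\{l>0\}$. Then an arc of $\{\Psi=0,\ x>0\}$ ends at $z_0$. At distance $t$ from $z_0$ we have $|\nabla\Psi|\le Ct|\log t|$. The claim follows from $\int_0dt/(t|\log t|)=\infty$.

Otherwise infinitely many components $U$ of the core shrink to $z_0$. The flux of $-\nabla\Psi$ through a regular level set in $U$ is at most $|U|$. By Fatou's lemma, $\int_{\partial U\setminus\{x=0\}}|\nabla\Psi|\le|U|$. If $\ell$ is the length of $\partial U\setminus\{x=0\}$, Cauchy–Schwarz gives $|U|\le\ell^2\le|U|\,\mu(\partial U)$. Hence $\mu(\partial U)\ge1$, and the claim follows again.

Take a radial cutoff equal to $1$ on $\{\rho_1<|z-z_0|<\rho_2\}$ and supported in $\{\rho_1/2<|z-z_0|<2\rho_2\}$. Its Dirichlet integral can be bounded by an absolute constant, so $Q$ is negative on it when $\rho_1\ll\rho_2$. Two such cutoffs with disjoint supports contradict $\psi\in\mathcal S$. ∎

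Let $\Lambda=[0,\infty)^2\setminus\{(0,0)\}$. The omitted point corresponds to the Sadovskii patch.

**Lemma 3.2.** Let $\psi\in\mathcal S(\gamma_0,k_0)$ with $(\gamma_0,k_0)\in\Lambda$, and let $K$ be a large closed half-disc. Put $j=1$ if $\gamma_0=0$ and $j=2$ otherwise. There is $\alpha\in(0,\frac12)$ such that, for $\tilde\Psi$ near $\Psi$ in $C^j(K)$ and $\gamma$ near $\gamma_0$, the measure $\tilde\mu=f'(\tilde\Psi)$ on $K$ satisfies
$$\tilde\mu(B_\rho(z))\le C\rho^{2\alpha},\qquad\text{and}\qquad\int_K|\tilde\Psi|^{-\theta}\le C_\theta\quad(0<\theta<1).$$
Moreover (2.7) holds on $K$, and $\tilde\mu\rightharpoonup\mu$ as $(\gamma,\tilde\Psi)\to(\gamma_0,\Psi)$.

*Proof.* If $\gamma_0=0$, then $k_0>0$ and the zero set is compact in $H$. Lemma 3.1 and (R) give everything.

Let $\gamma_0>0$. We check that every singular zero is a nondegenerate critical point. In $H$ it lies on $x=0$. There $\Psi_{xx}<0$ by Hopf's lemma applied to $-\psi_x$, while $\Psi_{xy}=0$ and $\Delta\Psi=0$. On $\partial H$ it requires $k_0=0$ and $x=\pm x_s$. There $\Psi_{xx}=0$ and $\Psi_{xy}=-b\ne0$.

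Near such a point, $|\nabla\tilde\Psi(z)|\ge c|z-\tilde z|$, where $\tilde z$ minimizes $|\nabla\tilde\Psi|$ locally. Rescaling shows that the annulus $|z-\tilde z|\sim\rho$ contributes at most $C_\theta\rho^{2-2\theta}$ to $\int|\tilde\Psi|^{-\theta}$. Summing over dyadic $\rho$ gives the integral bound.

Hence the densities of $\tilde\mu$ are bounded in $L^r$ for some $r>1$. They converge almost everywhere, and the other assertions follow. ∎

**Lemma 3.3.** Let $\psi\in\mathcal S(0,0)$ have core $\{|x|<l(y)\}$. Then $|\psi/y-u(x)|\le C_0y$ with an absolute constant $C_0$. Also $|l(y)-x_s|\le Cy$ for small $y$, and
$$-\psi_x(z)/y\to\infty\qquad\text{as }z\to(x_s,0).\tag{3.1}$$

*Proof.* The function $G((0,1),z')-\Pi(0,z')$ is $O(|z'|^{-3})$ at infinity, so it is integrable on $H$. Scaling and $0\le\omega\le1$ give the first bound.

It follows that $|u(l(y))-1|\le C_0y$ for small $y$. Since $b\ge c>0$ near $x_s$, we get $|l(y)-x_s|\le Cy$.

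The measure $\nu$ is $dy$ on the graph $x=l(y)$. By (2.4) and Fatou's lemma, the lower limit in (3.1) is at least $c\int_0dy/y-C=\infty$. ∎

In this case $\mu=dy/|\psi_x|\le C\,dy/y$ on the two arcs near the corners, and $|\nabla\Psi|\le C\sqrt y$ there. Also
$$\int h(l(y),y)^2\frac{dy}y\le2\|h/y\|_2\|h_x\|_2\le4\|h\|_D^2.$$
Combining this with Lemmas 3.1 and 3.2, we conclude the following for every $\beta$ and every $\psi\in\mathcal S(\beta)$. The form $Q$ is bounded on $D$, the measure $|\nabla\Psi|\mu$ is finite, and
$$\nabla\omega=(\nabla\Psi)\mu,\qquad\Psi\mu=\gamma\omega\qquad\text{in }H.\tag{3.2}$$

## 4. Nondegeneracy

**Proposition 4.1.** Let $\beta\in[0,\infty)^2$ and $\psi\in\mathcal S(\beta)$. Let $\varphi$ be even and continuous. Suppose that $\sigma=\varphi\mu$ is a finite measure, that $G|\sigma|$ is bounded, and that $\varphi=G\sigma$. Then $\varphi=0$.

*Proof.* Suppose $\varphi\ne0$. Both $\varphi$ and $\psi_x=G(\psi_x\mu)$ belong to $D$ and solve
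$$-\Delta h=h\mu.\tag{4.1}$$

**Step 1: nonzero solutions of (4.1) in $D\cap C(H)$ have at most two nodal domains.**

First, (4.1) has unique continuation in $D$. In each open quadrant, $h/\psi_x$ solves $\operatorname{div}(\psi_x^2\nabla(h/\psi_x))=0$. A weak solution of a planar, locally uniformly elliptic, divergence-form equation that vanishes on an open set vanishes on the whole connected domain [Al]. Vanishing passes from one quadrant to the other because $h$ is harmonic near $(0,y)$ for large $y$.

For test functions supported in a quadrant,
$$Q(h)=\int\psi_x^2\,|\nabla(h/\psi_x)|^2\ge0.$$
By density, $Q\ge0$ on odd functions. Hence $Q$ has index at most one on $D$. If there is $e$ with $Q(e)<0$, let $D_0$ be its $Q$-orthogonal complement; otherwise let $D_0=D$. Then $Q\ge0$ on $D_0$, and any $h\in D_0$ with $Q(h)=0$ solves (4.1).

Suppose a solution had three nodal domains. A nonzero combination of its restrictions to two of them would lie in $D_0$ and have $Q=0$. It would solve (4.1) and vanish on the third domain, which is impossible.

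**Step 2: two linearized Pohozaev identities.**

Define
$$a(x)=\int\Pi(x,z')\,d\sigma(z'),\qquad\dot\kappa=\int d\sigma=\int_{\mathbb R}a\,dx,\qquad\dot P=\int y\,d\sigma.$$
The function $a$ is even and integrable. By (3.2), both
$$w_1=\Psi_y\qquad\text{and}\qquad w_2=(1-\gamma)\,z\cdot\nabla\Psi-2\Psi$$
solve (4.1) in distributions. Their values on the axis and at infinity give $w_i=G(w_i\mu)+h_i$. Here $h_1$ is the Poisson extension of $u-1$, and $h_2=2k+(1+\gamma)y$.

Integrate against $\sigma$. By Fubini's theorem,
$$\int G(w_i\mu)\,d\sigma=\int w_i\varphi\,d\mu=\int w_i\,d\sigma.$$
Therefore $\int h_i\,d\sigma=0$, that is,
$$\int_{\mathbb R}(u-1)\,a\,dx=0,\qquad 2k\dot\kappa+(1+\gamma)\dot P=0.\tag{4.2}$$

**Step 3: signs on the axis.**

From now on we omit the points $\pm x_s$. Near any other point of the axis, $\mu$ either vanishes or has density $O(y^{\gamma-1})$ with $\gamma>0$. Hence, as $y\to0$,
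$$\varphi(x,y)/y\to a(x),\qquad\psi_x(x,y)/y\to-b(x).$$
Indeed, the ball $B_{y/2}(z)$ contributes $o(1)$ to these quotients. Outside it $G/y\le9\Pi$, and dominated convergence applies.

By Step 1, the positive and negative sets of $\varphi+t\psi_x$ are connected whenever both are nonempty. Arcs in $H$ joining interlaced pairs of boundary points must intersect. We conclude:

> **(N)** For no $t\in\mathbb R$ does $a-tb$ take strictly alternating signs at four increasing points.

Put $g=a/b$ on $(0,\infty)$. For $x>0$, the sign of $a-tb$ at $\pm x$ is the sign of $g(x)\mp t$.

For large $x$, the function $a$ is analytic. It is not identically zero there, by Cauchy uniqueness and unique continuation. Evenness of $\sigma$ gives $a(x)=\dot P/(\pi x^2)+O(x^{-4})$. Since $b\ge cx^{-3}$,
$$\dot P=0\quad\Longrightarrow\quad g(x)\to0\ \text{ as }x\to\infty.\tag{4.3}$$

By (N) with $t=0$ and evenness, $a$ cannot alternate at three positive points. After replacing $\varphi$ by $-\varphi$ if necessary, one of two cases holds on $(0,\infty)$.

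- **Case 1.** The function $a$ takes both signs, and every point where $a>0$ precedes every point where $a<0$.
- **Case 2.** We have $a\ge0$. Then $\dot\kappa>0$ and $\dot P\ge0$. So (4.2) forces $\dot P=0$, and $g\to0$ at infinity.

**Step 4: $g$ is nonincreasing and $\dot\kappa>0$.**

Suppose $0<x_1<x_2$ and $g(x_1)<t<g(x_2)$, with $t\ne0$.

If $t>0$, then in either case there is $x_3>x_2$ with $g(x_3)<t$. The signs of $a-tb$ at $-x_2,x_1,x_2,x_3$ are $+,-,+,-$.

If $t<0$, we are in Case 1, and there is $x_3\in(0,x_1)$ with $g(x_3)>0$. The signs at $-x_1,x_3,x_1,x_2$ are $-,+,-,+$.

Both contradict (N), so $g$ is nonincreasing. In Case 1 it is therefore bounded above by a negative constant for large $x$. Then $\dot P<0$ by the expansion of $a$ and (4.3), and (4.2) gives $\dot\kappa>0$. In Case 2 this is already known.

**Step 5: contradiction.**

Since $b=-u'$ and $u(\infty)=0$, we have $\int_0^\infty(u-u(0)/2)\,b\,dx=0$. Both $u$ and $g$ are nonincreasing. So there is a constant $g_*$ with $(u-u(0)/2)(g-g_*)\ge0$ on $(0,\infty)$. Using (4.2) and then (2.6),
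$$0\le2\int_0^\infty\Big(u-\frac{u(0)}2\Big)(g-g_*)\,b\,dx=\int_{\mathbb R}\Big(u-\frac{u(0)}2\Big)a\,dx=\Big(1-\frac{u(0)}2\Big)\dot\kappa<0.$$
This contradiction proves the proposition. ∎

## 5. Continuation to the Lamb dipole

**Proposition 5.1.** Let $\beta_0\in\Lambda$ and $\psi_0\in\mathcal S(\beta_0)$. For $\beta\in\Lambda$ near $\beta_0$, the set $\mathcal S(\beta)$ has exactly one element $\psi_\beta$ in a fixed small $C^1$ neighborhood of $\psi_0$. The map $\beta\mapsto\psi_\beta$ is continuous in $C^1$, and Lipschitz in the supremum norm on a disc containing the cores.

*Proof.* Since $f$ is not smooth, we use a Newton map with a smoothed inverse.

**The linear operator.** Extend potentials oddly in $y$. Choose $L$ so that $\psi_0\le y/2$ in $H\setminus B_L$. Choose a radial cutoff $\zeta\in C_c^\infty(B_{2L})$ equal to $1$ on $B_L$. Take $j,\alpha$ from Lemma 3.2 with $K=\bar B_{2L}\cap\bar H$. Let $X$ consist of the functions in $C^\alpha(\bar B_{2L})$ that are even in $x$ and odd in $y$. Put
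$$N_\beta(h)=G\big(\zeta f(h-y-k)\big),\qquad Th=G(h\mu).$$

For the measures of Lemma 3.2, the operators $h\mapsto G(\zeta h\tilde\mu)$ are uniformly bounded from $C^0$ to $C^{2\alpha}(\mathbb R^2)$. By Arzelà–Ascoli they are compact on $X$, and they converge to $T$ in operator norm as $\tilde\mu\rightharpoonup\mu$.

By Proposition 4.1, $1-T$ is invertible. The operator $(1-T)^{-1}-1=T(1-T)^{-1}$ maps $X$ into $C^{2\alpha}(\mathbb R^2)$. Composing it with a fine radial mollifier gives a bounded operator $R:X\to X\cap C^3$ with
$$\|1-(1+R)(1-T)\|\le\tfrac14.$$
In particular $1+R$ is invertible. So the fixed points of $N_\beta$ are those of
$$\Phi_\beta(h)=h-(1+R)(h-N_\beta h)=N_\beta h-R(h-N_\beta h).$$

**The fixed point.** By elliptic estimates there are $M,\alpha'>0$ such that $\|\Phi_\beta h\|_{C^{j,\alpha'}}\le M$ whenever $\|h-\psi_0\|_X\le1$ and $\beta$ is near $\beta_0$. The closed convex sets
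$$\mathcal B_\delta=\{h\in X:\|h-\psi_0\|_X\le\delta,\ \|h\|_{C^{j,\alpha'}}\le M\}$$
shrink to $\psi_0$ in $C^j$ as $\delta\to0$. By (2.7) and the operator convergence above, $\Phi_\beta$ has Lipschitz constant at most $\frac12$ on $\mathcal B_\delta$ when $\delta$ and $|\beta-\beta_0|$ are small.

The map $N_\beta(h)$ is also uniformly Lipschitz in $\beta$. Its derivatives are $-G(\zeta\tilde\mu)$ and $G(\zeta f(\tilde\Psi)\log|\tilde\Psi|)$, with $\tilde\Psi=h-y-k$, and Lemma 3.2 bounds both in $X$.

Thus, for $\beta$ near $\beta_0$, $\Phi_\beta$ maps $\mathcal B_\delta$ into itself and has a unique fixed point there, Lipschitz in $\beta$. Every fixed point within distance $\delta$ of $\psi_0$ in $X$ lies in $\mathcal B_\delta$.

The corresponding vorticities are continuous in $L^4$ as functions of $\beta$, so their potentials $\psi_\beta$ are continuous in $C^1$. In particular $\psi_\beta<y$ in $H\setminus B_L$, and the cutoff $\zeta$ can be removed.

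**Monotonicity and index.** Define the self-adjoint operator $T_\mu$ on $D$ by $\langle T_\mu h,h\rangle=\int h^2d\mu$. By Lemma 3.2 it is Hilbert–Schmidt, and
$$\|T_{\tilde\mu}-T_\mu\|_{HS}^2=\iint G^2\,d(\tilde\mu-\mu)\,d(\tilde\mu-\mu)\to0.$$
Eigenfunctions with nonzero eigenvalue are bounded, because $\sup_z\int G(z,\cdot)^2d\mu<\infty$. They are therefore continuous.

At $\psi_0$ the second even eigenvalue is less than $1$, by the index bound and Proposition 4.1. The top odd eigenvalue is $1$, by Step 1 of Section 4. It is simple, because the strong maximum principle forces a top eigenfunction to have one sign in a quadrant.

Hence the second even and second odd eigenvalues remain below $1$ at $\psi_\beta$. The first fact is the index bound. The second shows that $\partial_x\psi_\beta$, an odd eigenfunction with eigenvalue $1$, is the top one. It therefore has one sign for $x>0$, and the vorticity is Steiner. ∎

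**Proposition 5.2.** For every $\beta\in\Lambda$, the set $\mathcal S(\beta)$ has at most one element.

*Proof.* **The point $\beta=(1,0)$.** This is Burton's argument [B]. The function $v(x,\xi)=\psi(x,|\xi|)/|\xi|$, with $\xi\in\mathbb R^3$, is a positive solution of $-\Delta v=(v-1)_+$ in $\mathbb R^4$. It is harmonic outside a compact set and tends to zero. By moving planes [GNN] it is radial and decreasing, and its symmetries put the center at the origin.

On the ball $\{v>1\}$, the function $v-1$ is a positive Dirichlet eigenfunction with eigenvalue $1$. This fixes the radius $\rho$. Outside the ball $v=\rho^2/|(x,\xi)|^2$, and $C^1$ matching fixes the amplitude inside.

**A bound along branches.** Join $\beta$ to $(1,0)$ by a segment in $\Lambda$, and continue a given element of $\mathcal S(\beta)$ along it by Proposition 5.1. Put
$$\mathcal A=\tfrac12\|\psi\|_D^2-\int F(\Psi).$$
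By (2.5), $E/3\le\mathcal A\le E$.

Let $\psi,\psi'$ be nearby points of the branch. At fixed parameters, replacing $\psi$ by $\psi'$ changes this functional by
$$\tfrac12\int(\omega'-\omega)(\psi'-\psi)-\int\big[F(\Psi+\psi'-\psi)-F(\Psi)-f(\Psi)(\psi'-\psi)\big].$$
This is $o(|\beta'-\beta|)$, since the branch is Lipschitz and $\{\Psi=0\}$ is null. Hence
$$d\mathcal A=\kappa\,dk-\Big(\int_{\Psi>0}\Psi^q\Big(\frac{\log\Psi}q-\frac1{q^2}\Big)\Big)d\gamma.$$

By (2.2) and (2.5), the core has area at most $8E$ and $\int\Psi_+^q\le2E$. In particular $\kappa\le10E$. Also $\int\Psi_+^{q+1}\le C(2+E)^n$, with $C,n$ uniform on the segment. On $\{\Psi>1\}$ use $\log\Psi\le\log M+\Psi/M$ with $M=(2+E)^n$. Along the segment this yields
$$|\mathcal A'|\le C(2+\mathcal A)\log(2+\mathcal A).$$
So the energy stays bounded. By Lemma 2.2 and Proposition 5.1, the branch extends over the whole segment.

Any two such branches agree at $(1,0)$. The set where they agree is closed, and it is open by Proposition 5.1. So they agree at $\beta$. ∎

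## 6. Ground states

Fix $p$ and $k\ge0$. For $p<\infty$, put $A(\omega)=k\kappa(\omega)+\frac1p\int\omega^p$. For $p=\infty$, put $A(\omega)=k\kappa(\omega)$ and require $\omega\le1$. When $k=0$ the term $k\kappa$ is omitted. Call $\omega\ge0$ *admissible* if $A$ and $P$ are finite. For admissible $\omega\neq0$ define
$$J=A+P-E,\qquad I_k(\omega)=\max_{\lambda>0}J(\omega(\cdot/\lambda))=\max_{\lambda>0}\,(A\lambda^2+P\lambda^3-E\lambda^4).$$

The functional $I_k$ is dilation invariant. It is a smooth function of $(A,P,E)$ with gradient $(\lambda^2,\lambda^3,-\lambda^4)$, evaluated at the maximizing $\lambda$. That $\lambda$ equals $1$ exactly when
$$\mathcal N:=2A+3P-4E=0.$$
Near this surface, $I_k-J=O(\mathcal N^2)$.

Let $c_k=\inf I_k$. A *ground state* is a minimizer with $\mathcal N=0$. If $\mathcal N\le0$, the maximizing $\lambda$ is at most $1$, and $4I_k=2A\lambda^2+P\lambda^3$. Therefore
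$$\omega\ne0,\ \ \mathcal N(\omega)\le0\quad\Longrightarrow\quad2A+P\ge4c_k,\tag{6.1}$$
with equality only for ground states.

**Lemma 6.1.** Let $\omega_n$ be admissible. Suppose that $(A,P,E)(\omega_n)$ converges to a triple with $E>0$, $\mathcal N\le0$ and $2A+P\le4c_k$. Then, after translations, a subsequence converges weakly in $L^p$ (weak-$*$ if $p=\infty$) to a ground state.

*Proof.* We use concentration-compactness [Lo]. Put $\psi_n=G\omega_n$ and $w_n=(\psi_n-\theta y)_+$. We have $2E\le\theta P+\|\omega_n\|_p\|w_n\|_q$. So $\|w_n\|_q\ge c$ for a small fixed $\theta$. By (2.2) and interpolation, $\|w_n\|_2\ge c$. Moreover,
$$\int_{y<\delta}w_n^2\le C\delta^2,\qquad\int_{y>R}w_n^2\le\frac2{\theta R}\int(\psi_n-\theta y/2)_+^3\le\frac CR.$$
Thus $\|\psi_n\|_{L^3}\ge c$ on a fixed strip $\{\delta<y<R\}$, where $\psi_n$ is bounded in $H^1$. Summing the Sobolev inequality over rectangles of unit width, we find one on which the $L^3$ norm is bounded below. After translation, a subsequence satisfies $\omega_n\rightharpoonup\omega\ne0$.

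Choose compact sets $K_n$ exhausting $H$ so slowly that $\omega_n1_{K_n}\to\omega$ in $D^*$. This is possible by Rellich's theorem and (2.3). The remainder $\omega_n'=\omega_n1_{H\setminus K_n}$ tends weakly to zero in $D^*$. Hence
$$E(\omega_n)=E(\omega)+E(\omega_n')+o(1).$$
By lower semicontinuity, the same relation holds for $A$ and $P$ with "$\ge$".

If $\mathcal N(\omega)>0$, then $\mathcal N(\omega_n')<0$ for large $n$. Then (6.1) gives $(2A+P)(\omega_n')\ge4c_k$, which forces $\omega=0$. So $\mathcal N(\omega)\le0$. Since $(2A+P)(\omega)\le4c_k$, (6.1) shows that $\omega$ is a ground state. ∎

On $\{\mathcal N=0\}$, (2.3) gives $E\le CE^{(2q+2)/(q+2)}$, so $E$ is bounded away from zero. Lemma 6.1, applied to a minimizing sequence, shows that **ground states exist**.

Steiner symmetrization preserves $A$ and $P$ and does not decrease $E$. For a ground state it must therefore preserve $E$. The kernel $G$ is strictly decreasing in $|x-x'|$. By the strict Riesz inequality [LL, Theorem 3.9], almost every pair of nonzero horizontal slices is then symmetric decreasing about a common center. So **every ground state is a translate of a Steiner function**.

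**Lemma 6.2.** Let $\omega\ne0$ be admissible and Steiner, with $\mathcal N(\omega)=0$. Suppose it minimizes $I_k$ among admissible Steiner functions in a $D^*$ neighborhood. Then $\psi=G\omega\in\mathcal S(\gamma,k)$.

*Proof.* **First variation.** The function $\omega'=f(\Psi)$ is Steiner. It is admissible by (2.2), since $y\le2(\psi-y/2)$ on its support. It is the unique minimizer of the convex functional
$$\eta\mapsto A(\eta)+P(\eta)-\int\psi\eta;$$
for $p=\infty$ we use here that $\{\Psi=0\}$ is null. At $\omega$, this functional and $I_k$ have the same derivative in the direction $\omega'-\omega$. That derivative is nonnegative, so $\omega=\omega'$.

By (2.2), Lemma 2.1(b) and elliptic regularity, $\omega$ is bounded and has bounded support. Thus $\psi$ is a solution.

**Second variation.** Suppose (2.8) holds. For $h\in V$ put $\omega_t=f(\Psi+t\chi h)$. This is Steiner for small $t$. By (R), $(\omega_t-\omega)/t\rightharpoonup\chi h\mu$ with bounded total variation. Also $G(\omega_t-\omega)\to0$ uniformly. Hence $A$, $P$ and $E$ are differentiable at $t=0$, with derivatives linear in $h$.

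Choose $0\ne h\in V$ with $\mathcal N(\omega_t)=o(t)$. Then $I_k(\omega_t)=J(\omega_t)+o(t^2)$. Use
$$E(\omega_t)\ge\int\omega_t(\psi+th)-\tfrac12\|\psi+th\|_D^2$$
and the Legendre identity $(A-k\kappa)(\omega_t)=\int[\omega_t(\Psi+t\chi h)-F(\Psi+t\chi h)]$. They give
$$\begin{aligned}J(\omega_t)&\le\tfrac12\|\psi+th\|_D^2-\int F(\Psi+t\chi h)-t\int\omega_t(1-\chi)h\\&=J(\omega)+\frac{t^2}2\Big(\|h\|_D^2-\int(2\chi-\chi^2)h^2d\mu\Big)+o(t^2).\end{aligned}$$
Since $2\chi-\chi^2\ge\chi$, this contradicts minimality. ∎

For $(\gamma,k)\in\Lambda$, Propositions 5.1 and 5.2 now show that there is **exactly one Steiner ground state $\omega_k$**, and that $G\omega_k$ is continuous in $k$ in $C^1$.

## 7. The Sadovskii patch

**Proposition 7.1.** For $\gamma=k=0$ there is exactly one Steiner ground state $\omega_0$. Moreover $G\omega_k\to G\omega_0$ in $C^1$ as $k\downarrow0$.

*Proof.* Fix a Steiner ground state $\omega$ and put $\psi=G\omega$. All ground states have $P=4c_0$ and $E=3c_0$.

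**Step 1: $\omega$ is isolated in $D^*$ among Steiner ground states.**

Suppose not. By Lemmas 6.2 and 2.2 there are Steiner ground states $\omega^n\ne\omega$ with $\psi^n\to\psi$ in $C^1$. As in [CQYZZ], normalize the difference:
$$d_n=\sup_H\frac{|\psi^n-\psi|}{\sqrt y},\qquad\varphi_n=\frac{\psi^n-\psi}{d_n}=G\sigma_n,\qquad\sigma_n=\frac{\omega^n-\omega}{d_n}.$$

Fix $\varepsilon>0$. By (3.1), $-\psi_x\ge y/\varepsilon$ in a rectangular neighborhood of $(x_s,0)$. The first estimate of Lemma 3.3 is uniform in $n$. So there is $\eta>0$ such that $(l(y),y)$ and $(l_n(y),y)$ lie in this neighborhood for $y<\eta$ and large $n$. Since $\Psi(l(y),y)=0$ and $|\Psi(l_n(y),y)|\le d_n\sqrt y$,
$$|l_n(y)-l(y)|\le\varepsilon d_n\,y^{-1/2}\qquad(0<y<\eta).$$

Let $\theta(y)$ be a continuous cutoff, equal to $0$ for $y\le\eta/2$ and to $1$ for $y\ge\eta$. The third bound in (2.1) gives
$$|G((1-\theta)\sigma_n)|\le\frac\varepsilon\pi\int_0^\infty\log\frac{y+y'}{|y-y'|}\,\frac{dy'}{\sqrt{y'}}=C\varepsilon\sqrt y.\tag{7.1}$$

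By Lemma 3.1 and (R), $\theta\sigma_n=\varphi_n\,\theta\mu_n$, where $\theta\mu_n\rightharpoonup\theta\mu$ and $(\theta\mu_n)(B_\rho)\le C_\eta\rho$. Hence the functions $G(\theta\sigma_n)$ are equicontinuous and bounded by $C_\eta y/(1+|z|^2)$. They are precompact in the norm $\sup|\cdot|/\sqrt y$.

Since $\varepsilon$ is arbitrary, $(\varphi_n)$ is precompact in this norm too. Let $\varphi$ be a subsequential limit; it is even and has norm $1$. Estimate (7.1) also holds with $|\varphi|\mu$ in place of $\sigma_n$, because $\mu\le\varepsilon\,dy/y$ on the arcs below height $\eta$. Letting $n\to\infty$ and then $\varepsilon\to0$ gives $\varphi=G(\varphi\mu)$. The measure $|\varphi|\mu$ is finite and has a bounded potential. This contradicts Proposition 4.1.

**Step 2: $\omega$ is the limit of $\omega_k$.**

Choose $\delta>0$ so that $\omega$ is the only ground state in
$$\mathcal U=\{\omega'\text{ Steiner}:\ \omega'\le1,\ P(\omega')<\infty,\ E(\omega')=3c_0,\ \|\omega'-\omega\|_{D^*}\le\delta\}.$$
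On Steiner functions with $\omega'\le1$ and $P\le M$, the energy is weak-$*$ continuous, by Rellich's theorem and Lemma 2.1(b). On such sets weak-$*$ convergence therefore implies convergence in $D^*$. On $\mathcal U$ we have $I_k\ge k\kappa+P-3c_0$. So $I_k$ attains its minimum over $\mathcal U$ at some $\tilde\omega_k$. As $k\downarrow0$,
$$c_0\le I_0(\tilde\omega_k)\le I_k(\tilde\omega_k)\le I_k(\omega)\to c_0.$$

It follows that $P(\tilde\omega_k)\to4c_0$ and $k\kappa(\tilde\omega_k)\to0$. Every weak-$*$ limit point is a ground state in $\mathcal U$, so $\tilde\omega_k\to\omega$ in $D^*$.

For small $k$ the distance constraint is thus inactive. The energy constraint only fixes the dilation, under which $I_k$ is invariant. Hence the dilate of $\tilde\omega_k$ with $\mathcal N=0$ satisfies the hypotheses of Lemma 6.2. By Proposition 5.2 it equals $\omega_k$. The dilation factor tends to $1$, so $\omega_k\to\omega$ in $D^*$.

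The family $\omega_k$ does not depend on the choice of $\omega$. Therefore $\omega$ is unique. Lemma 2.2 upgrades the convergence to $C^1$ convergence of the potentials. ∎

## 8. Proofs of the theorems

For each $p$ we now have a unique Steiner ground state $\omega_k$ for every $k\ge0$. The family is continuous in each $L^r$ with $r<\infty$, and its supports are locally uniformly bounded. Write $\kappa_k,P_k,E_k$ for its mass, impulse and energy.

**Proof of Theorem 1.** Suppose $\omega\ge0$ satisfies
$$k\kappa(\omega)\le k\kappa_k,\qquad P(\omega)\le P_k,\qquad\|\omega\|_p\le\|\omega_k\|_p,\qquad E(\omega)\ge E_k.$$
The functional $I_k$ is strictly monotone in each of $A,P,E$, and $I_k(\omega)\ge c_k$. So these three quantities agree for $\omega$ and $\omega_k$. Thus $\omega$ is a ground state, and hence a translate of $\omega_k$.

Rescale $\omega_k$ to have unit impulse and unit $L^p$ norm. Its mass becomes
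$$m(k)=\kappa_k\big/\big(P_k^{\vartheta}\|\omega_k\|_p^{1-\vartheta}\big).$$
We have shown that the rescaled function is the unique maximizer of (1.1) for $m=m(k)$. When $k=0$, it is the unique maximizer for all $m\ge m_*:=m(0)$.

Next we show that $m(k)\to0$ as $k\to\infty$. For a fixed unit disc $B\subset H$,
$$c_k\le I_k(1_B)=k^2\Big(\frac{\pi^2}{4E(1_B)}+o(1)\Big).$$
Moving $B$ away from the axis makes $E(1_B)$ arbitrarily large, so $c_k=o(k^2)$. Since $2k\kappa_k\le4c_k$,
$$\kappa_k=o(k).\tag{8.1}$$
By (2.3) and (2.5), $m(k)^2\le C\kappa_k^2/E_k\le2C\kappa_k/k\to0$. By continuity, $m(k)$ takes every value in $(0,m_*]$. This proves existence and uniqueness for all $m$.

If $m(k_n)\to m>0$, then $k_n$ is bounded and each limit point $k$ has $m(k)=m$. This gives continuity in $m$. For $k>0$ the support avoids the axis, where $\Psi=-k$. For $k=0$ the core contains a half-disc about the origin, by (2.6). ∎

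**Proof of Theorem 2.** By dilation we may take $\lambda=1$. By multiplying $\omega$ by constants, only the ratio $\iota/m$ matters.

For $\gamma=1$, (2.5) gives
$$\|\omega_k\|_2^2=P_k,\qquad E_k-\tfrac12\|\omega_k\|_2^2=\tfrac12(P_k+k\kappa_k)=c_k.$$
From $P_k\le2E_k\le CP_k^{3/2}$ we get $P_k\ge c$. Hence $\kappa_k/P_k=m(k)P_k^{-1/4}\to0$. By continuity we may therefore assume one of two situations: either $(\iota,m)=(P_k,\kappa_k)$ for some $k$, or $k=0$, $\iota=P_0$ and $m\ge\kappa_0$.

Let $\omega$ be a competitor with $E(\omega)-\frac12\|\omega\|_2^2\ge c_k$. Then $J(t\omega)\le c_k(2t-t^2)$ for all $t>0$. For
$$t=\frac{2k\kappa+3P}{4E-\|\omega\|_2^2}>0$$
we have $\mathcal N(t\omega)=0$, so $J(t\omega)=I_k(t\omega)\ge c_k$. Hence $t=1$ and $\omega$ is a ground state. It is thus a translate of $\omega_k$. ∎

**Proof of Theorem 3.** By scaling, take $\bar\omega=\omega_k$. Yudovich solutions conserve $E$, $P$ and the distribution function of the vorticity. By (2.3), $E$ is continuous on $Y$.

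Take initial data converging to $\bar\omega$ in $Y$, and let $\omega^n$ be the corresponding solutions at arbitrary times. Then $\kappa$, $P$, $E$ and the $L^r$ norm of $\omega^n$ converge to those of $\bar\omega$. It suffices to show that a subsequence of translates converges to $\bar\omega$ in $Y$.

For $p<\infty$, Lemma 6.1 applies directly. For $p=\infty$, equimeasurability gives $(\omega^n-1)_+\to0$ in $L^2$, and then in $D^*$ by (2.3). So Lemma 6.1 applies to a subsequence of $\min(\omega^n,1)$.

By uniqueness of ground states, a subsequence of translates of $\omega^n$ converges weakly in $L^r$ to $\bar\omega$. Convergence of the norms makes this convergence strong. Finally, $\int(1+y)\omega^n\to\int(1+y)\bar\omega$, and Scheffé's lemma gives convergence in $Y$. ∎

**Proof of Theorem 4.** For $k>0$, Lemma 3.1 shows that the boundary of the core is a compact $C^1$ curve and that the zeros of $y\mapsto\Psi_k(0,y)$ are simple. Their number is locally constant in $k>0$, hence constant.

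By [QSW, Theorem 1.3], the variational Sadovskii core has the form $\{0<y<R,\ |x|<l(y)\}$ with $l>0$ on $[0,R)$. By Lemma 3.1, $\Psi_0(0,\cdot)$ therefore has exactly one positive zero, and it is simple. Also $\partial_y\Psi_0(0,0)>0$ by (2.6). Proposition 7.1 now shows that $\Psi_k(0,\cdot)$ has exactly two zeros for small $k>0$, and hence for all $k>0$. So the core is bounded by a single Jordan curve. The limit $m\to m_*$ follows from Theorem 1.

As $m\to0$ we have $k\to\infty$. Dilate the patch to unit area; this preserves the index of $Q$. Now $|\nabla\psi|$ and the speed are bounded by absolute constants. The flux constant becomes $k/\kappa_k$, which tends to infinity by (8.1). Since $\psi\le Cy$, the distance from the core to the axis tends to infinity.

Also $\mu\ge c\cdot$arclength on the boundary. So $\mu(B_1(z))\ge c$ at each boundary point $z$. Fix $R$ with $2\pi/\log R<c$. The logarithmic cutoff equal to $1$ on $B_1(z)$ and to $0$ outside $B_R(z)$ then has $Q<0$.

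The form $Q$ has index at most one on $D$, so no two such cutoffs have disjoint supports. Thus the diameter is at most $2R$, while the distance to the axis tends to infinity. ∎

## References

- [AC] K. Abe, K. Choi, *Stability of Lamb dipoles*, Arch. Ration. Mech. Anal. 244 (2022).
- [ACJSW] K. Abe, K. Choi, I.-J. Jeong, Y.-J. Sim, K. Woo, *Existence and stability of Sadovskii vortices: from patch to smooth vortices*, arXiv:2507.00910.
- [AJQZ] K. Abe, I.-J. Jeong, G. Qin, W. Zhan, *A variational family of traveling vortex dipoles: transition, uniqueness, and stability*, arXiv:2609.17962.
- [Al] G. Alessandrini, *Strong unique continuation for general elliptic equations in 2D*, J. Math. Anal. Appl. 386 (2012).
- [B] G. R. Burton, *Uniqueness for the circular vortex-pair in a uniform flow*, Proc. Roy. Soc. London A 452 (1996).
- [BNL] G. R. Burton, H. J. Nussenzveig Lopes, M. C. Lopes Filho, *Nonlinear stability for steady vortex pairs*, Comm. Math. Phys. 324 (2013).
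- [CJS] K. Choi, I.-J. Jeong, Y.-J. Sim, *On existence of Sadovskii vortex patch*, Ann. PDE (2025); arXiv:2406.11379.
- [CQYZZ] D. Cao, G. Qin, W. Yu, W. Zhan, C. Zou, *Existence, uniqueness and stability of steady vortex rings of small cross-section*, arXiv:2201.08232.
- [CQZZ] D. Cao, G. Qin, W. Zhan, C. Zou, *Uniqueness and stability of traveling vortex pairs for the incompressible Euler equation*, Ann. PDE (2025).
- [DMW] M. del Pino, M. Musso, J. Wei, *Nondegeneracy of the Sadovskii vortex*, arXiv:2609.13362.
- [DZ] G. S. Deem, N. J. Zabusky, *Vortex waves: stationary "V states," interactions, recurrence, and breaking*, Phys. Rev. Lett. 40 (1978).
- [FL] R. L. Frank, E. Lenzmann, *Uniqueness of non-linear ground states for fractional Laplacians in $\mathbb R$*, Acta Math. 210 (2013).
- [GH] C. García, S. V. Haziot, *Global bifurcation for corotating and counter-rotating vortex pairs*, arXiv:2204.11327.
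- [GNN] B. Gidas, W.-M. Ni, L. Nirenberg, *Symmetry and related properties via the maximum principle*, Comm. Math. Phys. 68 (1979).
- [HM] T. Hmidi, J. Mateu, *Existence of corotating and counter-rotating vortex pairs for active scalar equations*, arXiv:1601.02242.
- [HT1] D. Huang, J. Tong, *Steady contiguous vortex-patch dipole solutions of the 2D incompressible Euler equation*, Arch. Ration. Mech. Anal. (2025).
- [HT2] D. Huang, J. Tong, *A new variational approach to the Sadovskii vortices*, arXiv:2612.16441.
- [Li] C.-S. Lin, *Uniqueness of least energy solutions to a semilinear elliptic equation in $\mathbb R^2$*, Manuscripta Math. 84 (1994).
- [LL] E. H. Lieb, M. Loss, *Analysis*, 2nd ed., AMS, 2001.
- [Lo] P.-L. Lions, *The concentration-compactness principle in the calculus of variations. The locally compact case*, Ann. Inst. H. Poincaré Anal. Non Linéaire 1 (1984).
- [MW] R. Monneau, G. S. Weiss, *An unstable elliptic free boundary problem arising in solid combustion*, Duke Math. J. 136 (2007).
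- [Pi] R. T. Pierrehumbert, *A family of steady, translating vortex pairs with distributed vorticity*, J. Fluid Mech. 99 (1980).
- [QSW] G. Qin, Y.-J. Sim, K. Woo, *Geometric rigidity of variational Sadovskii vortices*, arXiv:2612.16260.
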